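# Torsion Ceresa cycles and relative Manin–Mumford for algebraic cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $g\ge 3$ we prove that the Gross–Schoen and Ceresa cycles have infinite order for every curve outside a proper Zariski closed subset of $M_g$. This follows from a relative Manin–Mumford theorem for cycles of arbitrary codimension on abelian schemes. The main arithmetic ingredient is a bound, polynomial in the degree of the ground field and the Faltings height, for Galois-invariant torsion in the cohomology of an abelian variety.

## 1. Introduction

Let $X$ be a smooth projective complex curve of genus $g\ge3$ and $e$ a divisor class of degree one. Let $\Delta_e\in \mathrm{CH}^2(X^3)$ be the Gross–Schoen cycle. Let
$$\mathrm{Ce}_e=[X]-[-1]_*[X]\in \mathrm{CH}_1(\mathrm{Jac}\,X)$$
be the Ceresa cycle, where $X$ is embedded by $x\mapsto x-e$. We write $\xi$ for a class with $(2g-2)\xi=K_X$.

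Zhang's paper [Zh] starts from the question of when $\Delta_e$ is nonzero in $\mathrm{CH}^2(X^3)_{\mathbb Q}$. The best general results are the following.

* Ceresa [Ce] proved nontriviality outside a countable union of proper subvarieties of $M_g$.
* Zhang [Zh] proved that $\Delta_\xi$ is torsion if and only if $\mathrm{Ce}_\xi$ is. He also proved a Northcott property for its height on complete subvarieties of $M_g$.
* Hain [H2] and Gao–Zhang [GZ] proved that the Ceresa normal function has maximal rank. Kerr–Tayou [KT] proved that the positive-dimensional part of its torsion locus is not Zariski dense.
* Gao–Zhang [GZ] found a dense open subset of $M_g$ in which the curves with torsion Ceresa cycle are defined over $\overline{\mathbb Q}$ and have bounded height.

These results allow a Zariski dense set of isolated torsion points of growing degree. We rule this out.

**Theorem A.** *Let $g\ge3$. There is a dense Zariski open subset $M_g^\circ\subset M_g$, defined over $\mathbb Q$, such that for every $X\in M_g^\circ(\mathbb C)$ and every $e$:*

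1. *$\Delta_e$ and $\mathrm{Ce}_e$ have infinite order in the Chow group.*
2. *If $\mathrm{Jac}\,X$ has Mumford–Tate group $\mathrm{GSp}_{2g}$, they have infinite order modulo algebraic equivalence.*

*Moreover, there are an integer $N_g\ge1$ and finitely many proper special subvarieties of $A_g$ with the following property. If $X$ is any complex curve of genus $g$ whose Jacobian lies in none of them, and $\Delta_\xi$ is torsion, then $N_g\Delta_\xi=0$.*

The torsion locus itself is not closed in general: in $M_3$ it has infinitely many components [LS].

For the general theorem, let $\pi:\mathcal A\to S$ be an abelian scheme over a smooth complex variety. Let $Z\in \mathrm{CH}^p(\mathcal A)$ have homologically trivial fibres. Put $V=R^{2p-1}\pi_*\mathbb Z(p)$, and let $\nu_Z(s)=\mathrm{AJ}(Z_s)$ be the normal function of $Z$. It is a section of the family $J(V)$ of intermediate Jacobians.

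An *abelian subscheme* of $J(V)$ is a family of subtori $J(W)$, where $W\subset V$ is a subvariation of type $\{(-1,0),(0,-1)\}$. We call a cycle *negligible* if some positive multiple is both algebraically trivial and Abel–Jacobi trivial. Torsion cycles are negligible.

**Theorem B.** *Suppose that $Z_s$ is negligible for a Zariski dense set of $s\in S(\mathbb C)$. Then a positive multiple of $\nu_Z$ is a section of an abelian subscheme $J(W)\subset J(V)$.*

*If $S,\mathcal A,Z$ are defined over $\overline{\mathbb Q}$, one can choose $W$ so that the Betti map of this section is generically submersive. In particular, $J(W)$ then has relative dimension at most $\dim S$.*

For zero-cycles, the second assertion is the relative Manin–Mumford theorem of Gao–Habegger [GH], which followed work of Masser and Zannier. In general the tori $J(V_s)$ are not algebraic, and the known bounds for torsion points of abelian varieties do not apply. We replace them by the following theorem, in which $h_F$ is the stable Faltings height.

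**Theorem C.** *Let $g\ge1$, $i\ge0$ and $j$ be integers with $i\ne2j$. There are constants $c,\kappa$, depending only on $g,i,j$, such that for every abelian variety $A$ of dimension $g$ over a number field $K$, the group*
$$H^i_{\text{ét}}(A_{\overline K},\mathbb Q/\mathbb Z(j))^{\mathrm{Gal}(\overline K/K)}$$
*has exponent at most $c\max\{[K:\mathbb Q],h_F(A)\}^{\kappa}$.*

The bound involves neither the discriminant of $K$ nor the norm of an auxiliary prime. This is what makes it usable at points of growing degree.

Section 2 proves Theorem C by combining isogeny estimates with invariant theory over $\mathbb Z$. Sections 3 and 4 treat torsion points of bounded height by the Pila–Zannier method, with an induction modelled on [GH]. Section 5 produces such points. It uses the Gao–Zhang argument for height inequalities, and shows that the Beilinson–Bloch height is constant along the torsion locus of a normal function. For Theorem A(1) alone, Section 5 can be replaced by [GZ, Theorem 1.1].

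We do not determine $M_g^\circ$ explicitly, and we do not prove the positivity conjecture [Zh, Conjecture 1.4.1].

**Conventions.** We fix $\overline{\mathbb Q}\subset\mathbb C$. Varieties are geometrically irreducible and quasi-projective, and $h$ denotes the Weil height for a projective embedding. Sets of bounded height are preserved by images under morphisms and by preimages under quasi-finite morphisms. A complex point of a $\overline{\mathbb Q}$-variety is *generic* if it lies in no proper closed $\overline{\mathbb Q}$-subvariety.

## 2. Proof of Theorem C

### 2.1. Almost invariant tensors

For a vector over a discrete valuation ring with valuation $v$, let $v(x)$ be the least valuation of its coordinates.

**Lemma 2.1.** *Fix integers $n_1,\dots,n_r\ge1$ and $m_1,\dots,m_r\ge0$. For every sufficiently divisible integer $e\ge1$ there is a constant $c$ with the following property.*

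*Let $\mathcal O$ be a discrete valuation ring. Let $\Gamma\subset\prod_a \mathrm{GL}_{n_a}(\mathcal O)$ be a subgroup whose $\mathcal O$-span contains $\lambda\prod_a M_{n_a}(\mathcal O)$, with $\lambda\ne0$. Suppose that $x\in\bigotimes_a(\mathcal O^{n_a})^{\otimes m_a}$ and $\psi:\Gamma\to\mathcal O^\times$ satisfy $v(\gamma x-\psi(\gamma)x)\ge k$ for all $\gamma\in\Gamma$. Then, for all $\gamma\in\Gamma$,*
$$k\le c\,\bigl(v(\lambda)+v(x)+v(\alpha(\gamma)-1)\bigr),\qquad \alpha(\gamma)=\psi(\gamma)^{-e}\prod_a\det(\gamma_a)^{em_a/n_a}.$$

*Proof.* Let $G=\prod_a\mathrm{SL}_{n_a}$ act on the tensor space over $\mathbb Z$. By Seshadri [Se], finitely many homogeneous invariants of positive degree cut out the null cone in every characteristic. Take $e$ divisible by their degrees and by all the $n_a$.

First work over an algebraically closed field. Suppose that a subgroup $\Gamma$ spans $\prod M_{n_a}$ and acts on a tensor $x\neq0$ by a character $\psi$. If $x$ were in the null cone, Kempf [Ke] would attach to the line through $x$ a canonical proper parabolic subgroup of $G$. The group $\Gamma$ would normalize it, and so preserve a nonzero proper subspace in one factor. This contradicts the spanning hypothesis.

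So $f(x)\ne0$ for one of our invariants $f$, of degree $e'$ say. Write $\gamma=(z_a)_a\gamma'$ with scalars $z_a$ and $\gamma'\in G$. Computing $f(\gamma x)$ in two ways gives $\psi(\gamma)^{e'}=\prod z_a^{e'm_a}$. Hence $\alpha(\gamma)=1$.

Now put $n=\sum n_a^2$. Consider the affine $\mathbb Z$-scheme of tuples $(\gamma^{(0)},\dots,\gamma^{(n)},\psi_0,\dots,\psi_n,x)$ with $\gamma^{(t)}\in\prod\mathrm{GL}_{n_a}$ and $\gamma^{(t)}x=\psi_tx$. Let $\Delta$ be the determinant of the $n$ vectors $\gamma^{(1)},\dots,\gamma^{(n)}\in\prod M_{n_a}$. For each coordinate $x_\mu$ of $x$, we have shown that
$$\Delta\cdot x_\mu\cdot\Bigl(\psi_0^e-\prod_a\det(\gamma_a^{(0)})^{em_a/n_a}\Bigr)$$
vanishes at every field-valued point. This function is therefore nilpotent, with an exponent depending only on the fixed integers.

In the situation of the lemma, Nakayama's lemma shows that the span of $\Gamma$ has a basis $\gamma^{(1)},\dots,\gamma^{(n)}$ in $\Gamma$. For this basis $v(\Delta)\le n\,v(\lambda)$. Take $\gamma^{(0)}=\gamma$, and evaluate the nilpotence relation modulo the ideal of elements of valuation at least $k$. ∎

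### 2.2. The bound

Call a quantity *controlled* if it satisfies a bound of the shape in Theorem C. We use two known estimates.

* Any abelian variety $K$-isogenous to $A$ is the target of a $K$-isogeny from $A$ of controlled degree (Masser–Wüstholz; see [GR, Théorème 1.4]).
* If $A$ is principally polarized, the absolute discriminant $D$ of $\mathrm{End}(A)$, for the trace form on $H_1$, is controlled [MW, main theorem and §6].

By Zarhin's trick we may replace $A$ by $(A\times A^\vee)^4$ and assume it principally polarized. Let $F\subset\overline{\mathbb Q}$ be generated by the images of all homomorphisms from the centre of $\mathrm{End}(A_{\overline K})_{\mathbb Q}$ to $\overline{\mathbb Q}$. It is Galois over $\mathbb Q$, of degree bounded in terms of $g$. After an extension of bounded degree, we may assume that $F\subset K$ and that all endomorphisms are defined over $K$.

Let $T=\prod_\ell T_\ell A$. The cohomology group of the theorem embeds in $T^{\otimes i}(j-i)\otimes\mathbb Q/\mathbb Z$. Suppose that it has an invariant element of order $N$.

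**Step 1: the Galois algebra is large.** This is the usual argument of Tate and Faltings. Let $R\subset\mathrm{End}(T)$ be the closed subring generated by Galois, and let $C$ be the commutant of $\mathrm{End}(A)$. We claim that $b_0C\subset R$ for a controlled integer $b_0\geq 1$.

A basis of $T$ identifies $\mathrm{End}(T)$ with the Tate module of $A^{2g}$. Galois and $C$ act by left multiplication. For $m\ge1$, the submodule $\Lambda=R+m!\,\mathrm{End}(T)$ is the Tate module of an abelian variety $K$-isogenous to $A^{2g}$. By the isogeny estimate, there are $u\in\mathrm{End}(A^{2g})$ and a controlled $b_0$ with
$$b_0\Lambda\subset u(\mathrm{End}(T))\subset\Lambda .$$
The middle term is $C$-stable and contains $b_0\cdot1$. Thus $b_0C\subset\Lambda$. Some value of $b_0$ occurs for infinitely many $m$, which proves the claim.

**Step 2: a congruence for determinants.** Let $\ell^k$ exactly divide $N$, with $k\geq 1$. Choose a finite extension of $\mathbb Q_\ell$ that contains $F$ and splits $\mathrm{End}(A)_{\mathbb Q}$. Let $\mathcal O$ be its ring of integers, with $v(\ell)=1$.

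Choose a maximal order $\mathcal M\simeq\prod_aM_{e_a}(\mathcal O)$ containing $\mathrm{End}(A)\otimes\mathcal O$. Traces on $\mathcal M$ are integral, so $D\mathcal M\subset\mathrm{End}(A)\otimes\mathcal O$. The Galois-stable lattice $T'=\mathcal M\cdot(T_\ell A\otimes\mathcal O)$ therefore satisfies
$$DT'\subset T_\ell A\otimes\mathcal O\subset T',\qquad T'=\bigoplus_aT_a^{\oplus e_a}.$$
Here the $T_a$ are Galois modules, of ranks $n_a$ with $\sum e_an_a=2g$. By Step 1, the span of Galois contains $b_0D\prod_a\mathrm{End}(T_a)$.

Let $\chi$ be the cyclotomic character. Our invariant element gives a primitive vector in $(T_\ell A)^{\otimes i}$ on which Galois acts by $\chi^{i-j}$ modulo $\ell^k$. In the decomposition of $T'^{\otimes i}$, one of its components
$$x\in\bigotimes_aT_a^{\otimes m_a},\qquad \sum m_a=i,$$
has $v(x)\le i\,v(D)$. Only finitely many shapes $(n_a,m_a)$ occur. So Lemma 2.1 gives positive integers $e$ and $c_1$, depending only on $g$ and $i$, with $(2g)!\mid e$ and
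$$k\le c_1\bigl(v(b_0D)+v(\alpha(\gamma)-1)\bigr),\qquad \alpha=\chi^{e(j-i)}\prod_a\det(T_a)^{em_a/n_a},\tag{2.1}$$
for all $\gamma\in\mathrm{Gal}(\overline K/K)$.

Let $\mathfrak q$ be a prime of good reduction whose norm is a rational prime $q\nmid N$. Put $\alpha_{\mathfrak q}=\alpha(\mathrm{Frob}_{\mathfrak q})$. By Weil, $\mathrm{tr}(u\,\mathrm{Frob}_{\mathfrak q}^r)$ is rational for all $u\in\mathrm{End}(A)_{\mathbb Q}$ and $r\ge0$. The projector onto $T_a^{\oplus e_a}$ lies in $\mathrm{End}(A)\otimes F$, so $\det(\mathrm{Frob}_{\mathfrak q}|T_a)^{e_a}\in F$. Hence $\alpha_{\mathfrak q}\in F$. It is a unit away from $q$, and all its complex absolute values equal $q^{w/2}$, where
$$w=e(2j-i)\ne0 .$$

**Step 3: class field theory.** Norms of ideals of $K$ form a subgroup of index at most $[K:F]$ in the ray class group of $F$ modulo $N$. Let $\mathcal U\subset(\mathbb Z/N)^\times$ be its preimage under $u\mapsto(u)$. Then $\mathcal U$ has index at most $[K:\mathbb Q]$.

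Let $u$ be an integer with class in $\mathcal U$. By Chebotarev's theorem we can choose $\mathfrak q$ as above, with $q$ totally split in $F$, such that
$$N_{K/F}\,\mathfrak q=(\varpi),\qquad \varpi\equiv u\pmod N.$$
Write $(\alpha_{\mathfrak q})=\prod_{\tau\in\mathrm{Gal}(F/\mathbb Q)}(\tau\varpi)^{r_\tau}$. For every complex conjugation $\iota\in\mathrm{Gal}(F/\mathbb Q)$, possibly trivial, we have $\alpha_{\mathfrak q}\cdot\iota\alpha_{\mathfrak q}=q^w$. So $r_\tau+r_{\iota\tau}=w$. It follows that the unit $\alpha_{\mathfrak q}/\prod(\tau\varpi)^{r_\tau}$ has all complex absolute values equal to $1$. It is therefore a root of unity.

Let $\mu$ be the number of roots of unity in $F$, and put $t=\mu w[F:\mathbb Q]/2$. This is a nonzero integer, bounded in terms of $g,i,j$ and independent of $\ell$ and $u$. We have shown that $\alpha_{\mathfrak q}^{\mu}\equiv u^t\pmod{\ell^k}$. By (2.1),
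$$k\le c_1\bigl(v(b_0D)+v(u^{|t|}-1)\bigr).$$

Let $N_1$ be the greatest common divisor of $N$ and all these integers $u^{|t|}-1$. Varying $\ell$, we find that $N$ divides $(b_0DN_1)^{c_1}$. The image of $\mathcal U$ in $(\mathbb Z/N_1)^\times$ is killed by $t$, so
$$\varphi(N_1)\le 2\,|t|^{\omega(N_1)}\,[K:\mathbb Q],$$
where $\omega$ counts prime factors. Hence $N_1\ll[K:\mathbb Q]^2$, and $N$ is controlled. ∎

## 3. Normal functions

Let $S$ be a smooth complex variety and $V$ a polarized integral variation of Hodge structure of weight $-1$. An admissible normal function $\nu$ is a section of $J(V)$ given by an extension of admissible variations
$$0\to V\to E\to\mathbb Z\to0 .$$
Normal functions of algebraic cycles are admissible. Admissibility is preserved by pullback and by morphisms of $V$.

Let $\mathcal E$ be the algebraic flat bundle attached to $E$. A superscript $1$ denotes the set of elements mapping to $1$. Consider the algebraic affine bundle $\mathcal T=F^0\mathcal E\cap\mathcal E^1$ over $S$. Since $V_{\mathbb C}=V_{\mathbb R}\oplus F^0V$, each fibre $\mathcal T_s$ has exactly one real point $b(s)$.

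Trivializing $E$ over a ball, or over the universal cover, gives a holomorphic map $\beta:\mathcal T\to E^1_{\mathbb C}$ and the real analytic *Betti map* $b$, with values in $E^1_{\mathbb R}$. We have $N\nu(s)=0$ if and only if $Nb(s)$ is integral. Since $b(s)\in F^0\cap\overline{F^0}$, Griffiths transversality gives
$$db(T^{1,0}_sS)\subset F^{-1}V_s\cap\overline{F^0V_s}=V_s^{-1,0}.\tag{3.1}$$

Call $\nu$ *flat* if $b$ is locally constant. If $\nu$ is torsion, then $E_{\mathbb Q}$ splits as a local system. If $E_{\mathbb Q}$ splits as a local system, then $\nu$ is flat. Indeed, by the theorem of the fixed part, the invariants of $E_{\mathbb Q}$ then form a constant subvariation surjecting onto $\mathbb Q$, and $b$ is its unique real lift of $1$ in $F^0$.

Let $2\rho(\nu)$ be the maximal rank of $db$. Let $\delta(\nu)$ be the dimension of the smallest rational affine subspace of $E^1_{\mathbb R}$ containing the image of $b$. Both can be computed on any ball. So both are unchanged by dominant base change, and also by multiplying $\nu$ by a nonzero integer. Clearly $2\rho(\nu)\le\delta(\nu)$.

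**Lemma 3.1.** *(a) The fibres of $b$ are complex analytic, of dimension at least $\dim S-\rho(\nu)$ at every point.*

*(b) If $\delta(\nu)=2\rho(\nu)$, then a positive multiple of $\nu$ is a section of an abelian subscheme of relative dimension $\rho(\nu)$.*

*Proof.* (a) For real $x$, the set $b^{-1}(x)$ is identified with $\beta^{-1}(x)$. The dimension bound holds on the dense set where $db$ has maximal rank. It holds everywhere by upper semicontinuity of the fibre dimension of $\beta$.

(b) Let $W_{\mathbb R}$ be the direction of the affine subspace defining $\delta$. It is rational and stable under monodromy. At points of maximal rank it is the image of $db$. So by (3.1) it is a Hodge substructure of type $\{(-1,0),(0,-1)\}$ at those points, and by continuity it is one everywhere. Modulo $W$, the map $b$ is constant and rational. ∎

Let $G$ be the Zariski closure of the monodromy group of $E_{\mathbb Q}$. The kernel of $G\to \mathrm{GL}(V_{\mathbb Q})$ acts on $E^1$ by translations. These translations form a local subsystem $U(S)\subset V_{\mathbb Q}$.

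**Lemma 3.2.** *$U(S)$ is a subvariation of Hodge structure, and $\nu$ is flat modulo $U(S)$.*

*Proof.* The image of $G$ in $\mathrm{GL}(V_{\mathbb Q})$ is reductive by Deligne's semisimplicity theorem. So $U(S)$ is the unipotent radical of $G^0$. At a very general point, $G^0$ is normal in the Mumford–Tate group [An]. Hence $U(S)$ is a Hodge substructure there, and by continuity everywhere. The group $G$ acts on $E_{\mathbb Q}/U(S)$ through a reductive quotient, so this extension splits as a local system. ∎

We use Ax–Schanuel in the following form, due to Bakker–Tsimerman [BT, §1.2]. Fix $s_0\in S$. Let $\Omega\to S$ be the Zariski closure of the leaf of parallel transports $\theta:\mathcal E_s\to E_{s_0,\mathbb C}$. Then $\Omega$ is a $G(\mathbb C)$-torsor. If an irreducible analytic germ of dimension $m$ in the leaf has Zariski dense projection to $S$, then its Zariski closure in $\Omega$ has dimension at least $m+\dim G$.

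**Lemma 3.3.** *Let $\Gamma$ be an irreducible analytic germ of dimension $m$ in $S$, with Zariski closure $Y$. Suppose that an algebraic subset $C\subset E^1_{\mathbb C}$ meets $\beta(\mathcal T_y)$ for all $y\in\Gamma$. Then*
$$\dim Y\ge\tfrac12\operatorname{rank}U(Y^{\rm sm})+m-\dim C .$$

*Proof.* Move to a smooth point of $\Gamma$ in $Y^{\rm sm}$, and form $G$, $U$ and $\Omega$ over $Y^{\rm sm}$. The lift of $\Gamma$ to the leaf lies in the constructible set
$$\Xi=\{(y,\theta)\in\Omega:\ C\cap\theta(\mathcal T_y)\neq\emptyset\}.$$
So $\dim\Xi\ge m+\dim G$.

Fix $y$ and $x\in C$. The group $U_{\mathbb C}$ acts freely on $\Omega_y$. On each orbit, the condition $x\in\theta(\mathcal T_y)$ defines either the empty set or an affine subspace with direction $\theta(F^0U_y)$. Such a subspace has codimension $\frac12\operatorname{rank}U$. Therefore
$$\dim\Xi\le\dim Y+\dim C+\dim G-\tfrac12\operatorname{rank}U .\qquad∎$$

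For $n\ge1$, let $B_n$ be the set of $s\in S$ for which there is an algebraic set $C\subset\mathcal E^1_s$ such that:

* $C$ is defined by polynomials of degree at most $n$, and $\dim C\le1$;
* $C\cap\mathcal T_s$ is finite;
* $\beta^{-1}(C)$ has positive dimension at some point $x\in C\cap\mathcal T_s$.

The next lemma is in the spirit of Baldi–Urbanik [BU].

**Lemma 3.4.** *The set $B_n$ is constructible.*

*Proof.* Consider tuples $(s,x,f_1,\dots,f_M)$, where $x\in\mathcal T_s$, the $f_i$ are polynomials of degree at most $n$ on $\mathcal E^1_s$, and $M$ is the dimension of the space of such polynomials. These tuples form an algebraic variety. The first two conditions on $C=\{f_1=\dots=f_M=0\}$ are constructible.

Extend each $f_i$ to nearby fibres by parallel transport, obtaining $\tilde f_i$. The connection is algebraic, so each finite jet of $\tilde f_i|_{\mathcal T}$ at $x$ depends algebraically on the tuple. The third condition says that
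$$\operatorname{length}\ \mathcal O_{\mathcal T,x}/(\tilde f_1,\dots,\tilde f_M,\mathfrak m_x^r)\ge r\quad\text{for all }r\ge1 .$$
For each $r$ this is a Zariski closed rank condition, so the intersection over all $r$ is closed. Now project to $S$. ∎

## 4. Torsion points of bounded height

Let $\pi:\mathcal A\to S$ be an abelian scheme over a smooth variety, defined over a number field $k$, and put $V=R^{2p-1}\pi_*\mathbb Z(p)$. For $s\in S(\overline{\mathbb Q})$ we have
$$J(V_s)_{\rm tors}=H^{2p-1}_{\text{ét}}(\mathcal A_s,\mathbb Q/\mathbb Z(p)).$$
So each $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/k)$ maps $J(V_s)_{\rm tors}$ isomorphically onto $J(V_{\sigma s})_{\rm tors}$.

Let $\nu$ be any admissible normal function in $J(V)$. Call $s\in S(\overline{\mathbb Q})$ an *arithmetic torsion point* if $\nu(s)$ is torsion and $\nu(\sigma s)=\sigma\nu(s)$ for all $\sigma$. This property is preserved by enlarging $k$ and by pullback along $k$-morphisms. We enlarge $k$ when necessary without comment.

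We need an algebraic description of negligible cycles. An algebraically trivial cycle on an abelian variety $A$ has the form $\Gamma_*a$, where $a\in\mathrm{Jac}\,C$ for a smooth projective curve $C$ and $\Gamma\in \mathrm{CH}^p(C\times A)$. Taking the identity component of the kernel of $\mathrm{AJ}\circ\Gamma_*$, we see that $z$ is negligible if and only if
$$mz=\Gamma_*a,\qquad a\in B,\qquad \Gamma_*H_1(B,\mathbb Q)=0\tag{4.1}$$
for some $m\ge1$, some $C$ and $\Gamma$, and some abelian subvariety $B\subset\mathrm{Jac}\,C$.

The last condition can be tested in étale cohomology. So negligibility is preserved by automorphisms of $\mathbb C$. The data (4.1) can also be spread out and specialized to $\overline{\mathbb Q}$. In particular, they can be chosen over $\overline{\mathbb Q}$ if $A$ and $z$ are defined over $\overline{\mathbb Q}$.

**Lemma 4.1.** *(a) Let $\nu=\nu_Z$ with $Z$ defined over $k$. If $s\in S(\overline{\mathbb Q})$ and $Z_s$ is negligible, then $s$ is an arithmetic torsion point.*

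*(b) Let $Y\to S$ be a morphism from a smooth variety over $\overline{\mathbb Q}$. Suppose that $\nu$ is flat on every $k$-conjugate of $Y$. If one point of $Y(\overline{\mathbb Q})$ maps to an arithmetic torsion point, then all do.*

*Proof.* (a) In (4.1) write $a=ma'$ with $a'\in B(\overline{\mathbb Q})$. Then $z'=Z_s-\Gamma_*a'$ is a torsion cycle, and $\mathrm{AJ}(\sigma z')=\nu(\sigma s)$ for all $\sigma$. On homologically trivial torsion cycles, the Abel–Jacobi map agrees with Bloch's map to $H^{2p-1}_{\text{ét}}(\cdot,\mathbb Q/\mathbb Z(p))$, which is Galois equivariant [Bl].

(b) Let $N$ be the order of $\nu$ at the given point. Both $\nu|_{\sigma Y}$ and $\sigma(\nu|_Y)$ are sections of the finite étale sheaf $\frac1NV/V$ on $\sigma Y$. They agree at one point, hence everywhere. ∎

**Theorem 4.2.** *If $S$ contains a Zariski dense set $\Sigma$ of arithmetic torsion points of bounded height, then $\delta(\nu)=2\rho(\nu)$.*

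We first carry out the point counting. We use the block form of the Pila–Wilkie theorem ([Pi, Theorem 3.6]; see also [BN]). Let $P\subset\mathbb R^r$ be bounded and subanalytic, and let $\varepsilon>0$. Then, with $O(H^\varepsilon)$ exceptions, each rational point of $P$ of height at most $H$ lies on a smooth positive-dimensional semialgebraic set whose germ at that point is contained in $P$. The complexity of these sets is bounded in terms of $P$ and $\varepsilon$.

Cutting by affine subspaces gives an integer $n=n(P,\varepsilon)$ with the following property. Each non-exceptional point is an endpoint of an arc in $P$ lying on an irreducible algebraic curve of degree at most $n$.

**Lemma 4.3.** *Under the hypothesis of Theorem 4.2, with $\dim S\ge1$, some $B_n$ is Zariski dense.*

*Proof.* Suppose not. We may assume that $S$ is closed in an affine space over $k$. Since heights on $\Sigma$ are bounded, there is a compact semialgebraic set $\mathcal K\subset S(\mathbb C)$ containing at least half of the $k$-conjugates of each $s\in\Sigma$.

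The Faltings heights of the $\mathcal A_s$, for $s\in\Sigma$, are also bounded. Let $N(s)$ be the order of $\nu(s)$. Since $\nu(s)$ is fixed by $\mathrm{Gal}(\overline{\mathbb Q}/k(s))$, Theorem C gives $\eta>0$ with
$$[k(s):k]\gg N(s)^{\eta}\qquad(s\in\Sigma).\tag{4.2}$$

Cover $\mathcal K$ by finitely many closed coordinate balls, near each of which $b$ is real analytic. Outside the Zariski closure $\overline{B_1}$, the fibres of $b$ are discrete, because one may take $C$ to be a point in the definition of $B_1$. By o-minimality they are finite and of bounded size there. So $\mathcal K\setminus\overline{B_1}$ is a finite union of subanalytic sets $\mathcal K_i$, each mapped homeomorphically by $b$ onto a bounded subanalytic set $P_i$. Put $n=\max_i n(P_i,\eta/2)$.

The $\overline{\mathbb Q}$-points of the proper closed set $\overline{B_n}$ lie in a proper closed subset $R\subset S$ defined over $k$. Indeed, their Zariski closure is defined over $\overline{\mathbb Q}$, and we may take the union of its conjugates.

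Let $s\in\Sigma\setminus R$. No conjugate of $s$ lies in $\overline{B_n}\supset\overline{B_1}$, and $\nu$ has order $N(s)$ at each conjugate. By (4.2), the conjugates give $\gg N(s)^\eta$ distinct rational points of height $\ll N(s)$ in one of the $P_i$. In particular, each value of $N(s)$ occurs only finitely often. Since $\Sigma\setminus R$ is infinite, we can take $N(s)$ as large as we like.

For large $N(s)$, some conjugate $s'\in\mathcal K_i$ has $b(s')$ non-exceptional. So $b(s')$ is an endpoint of an arc in $P_i$ lying on an irreducible complex curve $C$ of degree at most $n$. Such a curve is cut out by polynomials of degree at most $n$. The curve $C$ has infinitely many real points and $\mathcal T_{s'}$ has only one, so $C\cap\mathcal T_{s'}$ is finite. The arc lifts to $\mathcal K_i$, so $\beta^{-1}(C)$ has positive dimension at the point $b(s')\in\mathcal T_{s'}$. Thus $s'\in B_n$, a contradiction. ∎

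*Proof of Theorem 4.2.* We use induction on $\dim S$. If $S$ is a point, then $\nu$ is torsion and $\delta(\nu)=0$. Assume $\dim S\ge1$, and write $\rho=\rho(\nu)$.

**Step 1.** There is a complex subvariety $Y\subset S$ of positive dimension, containing a generic point of $S$, such that
$$\dim Y\ge r+\dim S-\rho,\qquad 2r=\operatorname{rank}U(Y^{\rm sm}).\tag{4.3}$$

If $\rho<\dim S$, choose a generic point where $db$ has maximal rank. Apply Lemma 3.3 to the fibre of $b$ through it, with $C$ a point.

If $\rho=\dim S$, then by Lemmas 3.4 and 4.3 some $B_n$ contains a generic point $s$. The corresponding set $\beta^{-1}(C)$ contains a curve germ that meets $\mathcal T_s$ and is not contained in it. Apply Lemma 3.3 to its projection, with $m=1$ and $\dim C\le1$.

**Step 2.** Spread out $Y$ over $\overline{\mathbb Q}$. After shrinking, we get a smooth variety $T$ and a subvariety $\mathcal Y\subset S\times T$ with these properties:

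* $\mathcal Y\to T$ is smooth, has irreducible fibres, and is a topological fibration;
* one complex fibre is a dense open subset of $Y$;
* $\mathcal Y\to S$ is dominant, because $Y$ contains a generic point.

The image of the fundamental group of a fibre is normal in $\pi_1(\mathcal Y)$. So the $U(\mathcal Y_t)$ form a local subsystem $U$ of $V_{\mathbb Q}$ on $\mathcal Y$, of rank $2r$. By Lemma 3.2 it is a subvariation, and $\nu$ is flat modulo $U$ on every fibre.

The map $\mathcal Y\to S$ is an immersion on each fibre. Replacing $T$ by a suitable smooth locally closed $\overline{\mathbb Q}$-subvariety, we can therefore make $\mathcal Y\to S$ dominant and generically finite. Then $\dim T=\dim S-\dim Y$. Pulling back $\Sigma$ to the quasi-finite locus gives a dense set $\Sigma'\subset\mathcal Y$ of arithmetic torsion points of bounded height.

**Step 3.** Let $f$ be an integral multiple of the orthogonal projector of $V_{\mathbb Q}$ with kernel $U$, chosen nonzero and preserving $V$. At a $\overline{\mathbb Q}$-point of $\mathcal Y$ it is a Hodge class on an abelian variety. By Deligne's theorem [De] it is absolute Hodge, so it is fixed by an open subgroup of Galois. Since $f$ is flat, after enlarging $k$ it commutes with the Galois action at all points.

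Thus $\Sigma'$ consists of arithmetic torsion points of $\nu_1=f\circ\nu$. Moreover $\nu_1$ is flat on all fibres of $\mathcal Y\to T$, and $\delta(\nu)\le\delta(\nu_1)+2r$.

Choose a locally closed $\overline{\mathbb Q}$-subvariety $S_1\subset\mathcal Y$ étale over $T$. Its points over the image of $\Sigma'$ are dense and have bounded height. By Lemma 4.1(b) they are arithmetic torsion points of $\nu_1$. Flatness along the fibres gives $\delta(\nu_1)=\delta(\nu_1|_{S_1})$. Since $\dim S_1<\dim S$, the induction hypothesis and (4.3) give
$$\delta(\nu)\le\delta(\nu_1|_{S_1})+2r\le2\dim S_1+2r=2(\dim S-\dim Y)+2r\le2\rho .\qquad∎$$

## 5. Heights

Let $\mathcal A\to S$ have relative dimension $g$, and let $Z\in \mathrm{CH}^p(\mathcal A)$ have homologically trivial fibres. Assume that all are defined over a number field $k$. Put $d=g-p$.

By Deninger–Murre [DM], $\mathrm{CH}^p(\mathcal A)_{\mathbb Q}$ is a finite direct sum of subspaces on which each $[n]^*$ acts by $n^i$. Call a class *normalized* if it lies in the subspace with $i=2p-1$. The projector onto this subspace is a polynomial in $[2]^*$. A nonzero integral multiple of it preserves negligibility of fibres and multiplies $\nu_Z$ by a nonzero integer. So we assume from now on that $Z$ is normalized.

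In the Leray decomposition, $[n]^*$ acts on $H^a(S,R^i\pi_*\mathbb Q)$ by $n^i$. Hence the cohomology class of $Z$ lies in $H^1(S,V_{\mathbb Q})$, where it is the class of the extension $E_{\mathbb Q}$. By Section 3, over $S$ or any smooth variety mapping to $S$,
$$\nu_Z\text{ is torsion}\ \Longrightarrow\ [Z]=0\text{ in }H^{2p}(\mathcal A,\mathbb Q(p))\ \Longrightarrow\ \nu_Z\text{ is flat}.\tag{5.1}$$

Fix a symmetric, rigidified, relatively ample line bundle $\Theta$ on $\mathcal A$. Put $P=m^*\Theta-p_1^*\Theta-p_2^*\Theta$ on $\mathcal A\times_S\mathcal A$, where $m$ is the addition map. It has a canonical integrable adelic extension $\overline P$ [YZ, §6.1]. Define
$$\Phi(Z)=p_{2*}\bigl(p_1^*Z\cdot c_1(P)^{2d+1}\bigr)\in \mathrm{CH}^{d+1}(\mathcal A),\qquad h_Z(s)=\langle Z_s,\Phi(Z)_s\rangle .$$
Here $\langle\ ,\ \rangle$ is the Beilinson–Bloch pairing, divided by the degree of a field of definition. For abelian varieties it was constructed unconditionally by Künnemann [K2]. We use the identity
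$$h_Z(s)=\overline P^{\,2d+1}\cdot[Z_s\times Z_s],\tag{5.2}$$
normalized in the same way. For a curve in its Jacobian this is due to Zhang [Zh, Theorems 1.5.6 and 2.3.5]. The general case is [Gu, Theorem 1.3].

### 5.1. A height inequality

The following argument is adapted from [GZ].

**Proposition 5.1.** *Put $j=\dim S-\rho(\nu_Z)$. After shrinking $S$, there are regular functions $\phi_1,\dots,\phi_j$ over $\overline{\mathbb Q}$ and a constant $c$ such that*
$$h(s)\le c\Bigl(|h_Z(s)|+\sum_ih(\phi_i(s))+1\Bigr)\qquad\text{for all }s\in S(\overline{\mathbb Q}).$$

*Proof.* Shrink $S$ so that it is affine and $Z=\sum n_aZ_a$, where each $Z_a$ is flat over $S$ and has a resolution $\tilde Z_a$ that is smooth over $S$ and birational on fibres. By (5.2), $h_Z$ is the height function of the adelic line bundle
$$\overline L=\sum_{a,a'}n_an_{a'}\langle\overline P,\dots,\overline P\rangle_{\tilde Z_a\times_S\tilde Z_{a'}/S},$$
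formed with the Deligne pairing of [YZ, Chapter 4]. Its curvature is the fibre integral of $c_1(\overline P)^{2d+1}$ over $Z\times_SZ$.

In flat real coordinates $x,x'$ on the two factors, $c_1(\overline P)=\sum q_{il}\,dx_i\wedge dx'_l$, where $q$ is the Riemann form up to sign. Identify $V$ with $(\bigwedge^{2d+1}H_1)(-d)$. The Betti coordinate $b_I(s)$ is the integral of $dx_I$ over a chain bounding $Z_s$. By Stokes' formula, $db_I=\pm\int_{Z/S}dx_I$. Hence
$$c_1(\overline L)=\pm(2d+1)!\sum_{|I|=|J|=2d+1}\det(q_{IJ})\,db_I\wedge db_J .$$
The form $\det(q_{IJ})$ is a polarization of $V$ up to sign. By (3.1), for a suitable sign $\epsilon$, the form $\epsilon\, c_1(\overline L)$ is semipositive with kernel $\ker db$.

Choose $\phi_1,\dots,\phi_j$ whose differentials are independent on $\ker db$ at a point of maximal rank. Put $\overline M=\epsilon\overline L+\sum\phi_i^*\overline{\mathcal O}(1)$, with Fubini–Study metrics. Its curvature is semipositive everywhere and positive somewhere.

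By the definition of an adelic line bundle, there are model line bundles $\overline M_n^\pm$ on compactifications of $S$, both converging to $\overline M$, with $\overline M_n^-\le\overline M\le\overline M_n^+$. Regard the metric of $\overline M$ as a singular metric on $M_n^+$. Its local weights are bounded above, so they extend plurisubharmonically across the boundary. Boucksom's volume inequality [Bo, Theorem 1.2] gives
$$\operatorname{vol}(M_n^+)\ge\int_{S(\mathbb C)}c_1(\overline M)^{\dim S}>0 .$$
The geometric volumes of $M_n^+$ and $M_n^-$ have the same limit [YZ, §5.2]. So $M_n^-$ is big for large $n$. By Kodaira's lemma, on a dense open subset its height is at least a positive multiple of $h$ minus a constant. The same then holds for $\overline M$. ∎

### 5.2. Constancy along torsion loci

We recall Beilinson's description of local heights [Be, §§2–4]. Let $v$ be a place of a number field $K$. If $v$ is finite, let $H^*_v(\cdot,n)$ be continuous étale cohomology over $K_v$ with coefficients $\mathbb Q_\ell(n)$, where $v\nmid\ell$. If $v$ is infinite, let it be the real Deligne cohomology of the corresponding complex variety. For a point, $H^1_v(\mathrm{pt},1)$ is $\mathbb Q_\ell$ or $\mathbb R$, and the class of $a\in K^\times$ is $\operatorname{ord}_va$ or $-\log|a|_v$ respectively.

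Let $z,w$ be disjoint cycles of codimensions $p$ and $g+1-p$ on an abelian variety $A/K$, whose classes in $H_v^*$ vanish. Choose $\gamma\in H_v^{2p-1}(A\setminus|z|,p)$ with boundary $[z]$. The *local index* is the trace of $\gamma\cup[w]$ in $H^1_v(\mathrm{pt},1)$.

For infinite $v$, this is the archimedean height pairing. For finite $v$, it is the intersection number $\bar z\cdot\bar w$ on a regular model, provided that the extension $\bar z$ has zero $\ell$-adic class on the model over $\mathcal O_{K_v}$.

For suitable $\ell$, this last condition holds for the extensions defining Künnemann's pairing. Indeed, after enlarging $K$, his results [K1], [K2, Theorem 1.6] give a regular projective model of $A$ and an extension $\bar z$ that is numerically trivial on every component of every special fibre. Geometrically, each component is a bundle of smooth projective toric varieties over an abelian variety. Its motive is therefore a sum of Tate twists of the motive of that abelian variety.

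By Clozel's theorem [Cl], for an abelian variety over $\overline{\mathbb F}_v$, numerical and $\ell$-adic homological equivalence agree for infinitely many $\ell$. Taking products, we may choose one such $\ell$ for finitely many abelian varieties at once. The class of $\bar z$ on the geometric special fibre then vanishes on each component, so it lies in the part of negative weight. It is fixed by Frobenius, so it is zero. Finally, the group $H^{2p-1}(\cdot,\mathbb Q_\ell(p))$ of this fibre has negative weights, so its Frobenius coinvariants vanish. By proper base change, the class of $\bar z$ on the model is zero.

Thus $\langle z,w\rangle$ is the usual weighted sum of the local indices, with $\ell$ chosen suitably at each finite place.

**Proposition 5.2.** *Suppose that $S$ is a curve and $\nu_Z$ is torsion. Then $h_Z$ is constant on $S(\overline{\mathbb Q})$.*

*Proof.* Fix $s,s'\in S(\overline{\mathbb Q})$. Use the moving lemma and shrink $S$ around $s$ and $s'$. We may then represent $Z$ and $Z'=\Phi(Z)$ by disjoint cycles flat over $S$. By (5.1) we have $[Z]=0$ in Betti cohomology, and hence also $[Z']=0$.

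Choose $\gamma\in H^{2p-1}(\mathcal A\setminus|Z|,\mathbb Q(p))$ with boundary $[Z]$, and put
$$\kappa=\pi_*(\gamma\cup[Z'])\in H^1(S,\mathbb Q(1)).$$
Since $[Z']=0$, this does not depend on $\gamma$. The construction therefore defines a morphism of mixed Hodge structures $\mathbb Q\cdot[Z]=\mathbb Q(0)\to H^1(S,\mathbb Q(1))$. By Abel's theorem, $\kappa$ is the class of some $f\in\mathcal O(S_{\mathbb C})^\times\otimes\mathbb Q$.

The divisor of $f$ is supported at the boundary of $S$, so we may take $f$ over $\overline{\mathbb Q}$. Let $K$ be a large number field of definition. By the comparison theorem, the identity $\kappa=[f]$ holds in geometric étale cohomology, and so also for every complex embedding of $K$.

We claim that the class of $Z$ in $H^{2p}_v(\mathcal A,p)$ vanishes for every $v$. It vanishes in geometric cohomology, and it is an eigenvector of $[2]^*$ with eigenvalue $2^{2p-1}$. This eigenvalue does not occur in the geometric $H^{2p-2}$ of $\mathcal A$. In the geometric $H^{2p-1}(p)$, its eigenspace is the space $I$ of invariants of $V$ under geometric monodromy.

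* For infinite $v$, the class therefore comes from $I_{\mathbb C}/(F^0+I_{\mathbb R})$. This group is zero, because $I$ is pure of weight $-1$.
* For finite $v$, the class comes from $H^1(K_v,I_\ell)$, by Hochschild–Serre. By semisimplicity of geometric monodromy, $I_\ell$ is a Galois direct summand of $V_{s,\ell}=V_s\otimes\mathbb Q_\ell$. The weight-monodromy theorem for abelian varieties gives $H^0(K_v,V_{s,\ell})=0$. Duality and the Euler characteristic formula then give $H^2=H^1=0$.

This proves the claim. Applying $\Phi$, the class of $Z'$ vanishes too.

We can now repeat the construction of $\kappa$ in $H_v^*$. This gives $\kappa_v\in H^1_v(S,1)$, whose values at $s$ and $s'$ are the local indices of $(Z_s,Z'_s)$ and $(Z_{s'},Z'_{s'})$. The class $\kappa_v-[f]$ vanishes geometrically, so it comes from $H^1_v(\mathrm{pt},1)$. Hence $\kappa_v(s)-\kappa_v(s')$ is the class of $f(s)/f(s')$. Summing over $v$, the product formula gives $h_Z(s)=h_Z(s')$. ∎

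**Corollary 5.3.** *For arbitrary $S$, if $s\in S(\overline{\mathbb Q})$ and $Z_s$ is negligible, then $h_Z(s)=0$.*

*Proof.* With the data (4.1), choose a smooth curve $Y\to B$ whose image contains $0$ and $a$. The cycles $\Gamma_*y$ form a family on $\mathcal A_s\times Y$ with zero normal function. Apply Proposition 5.2 to its normalized component. ∎

### 5.3. Finding points of bounded height

**Proposition 5.4.** *Suppose that $Z_s$ is negligible for a Zariski dense set of $s\in S(\overline{\mathbb Q})$. Then $S$ contains a Zariski dense set of arithmetic torsion points of $\nu_Z$ of bounded height.*

*Proof.* Shrink $S$ as in Proposition 5.1. Let $s\in S(\overline{\mathbb Q})$ be a point with $Z_s$ negligible, and let $N$ be the order of $\nu_Z(s)$. The zero locus of $N\nu_Z$ is algebraic by Brosnan–Pearlstein [BP]. Among its components through $s$, let $Y$ be one of maximal dimension. By Lemma 3.1(a), $\dim Y\ge j$.

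By (5.1), the class of $Z$ vanishes over a resolution of $Y$. By comparison with étale cohomology, the same holds for $\sigma Y$, for every $\sigma\in\mathrm{Aut}(\mathbb C/k)$. So $\nu_Z$ is flat on a resolution of each $\sigma Y$.

If $\sigma$ fixes $\overline{\mathbb Q}$, then $\sigma Y$ contains $s$, so $N\nu_Z$ vanishes on it. Thus $\sigma Y$ is one of finitely many components. It follows that $Y$ is defined over $\overline{\mathbb Q}$. By Lemma 4.1, all points of $Y(\overline{\mathbb Q})$ are arithmetic torsion points.

Each point of $Y(\overline{\mathbb Q})$ can be joined to $s$ by a smooth curve mapping to $Y$. So Proposition 5.2 and Corollary 5.3 give $h_Z=0$ on $Y(\overline{\mathbb Q})$.

By Proposition 5.1, every $\overline{\mathbb Q}$-fibre of $\phi=(\phi_i):Y\to\mathbb A^j$ has bounded height. A positive-dimensional variety has points of unbounded height, so $\phi|_Y$ is quasi-finite. Since $\dim Y\ge j$, it is dominant. Therefore the points of $Y$ at which all $\phi_i$ are roots of unity are dense in $Y$.

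Proposition 5.1 bounds the heights of these points independently of $Y$. Their union over all $s$ is the required set. ∎

## 6. Proofs of Theorems B and A

**Proof of Theorem B.** Suppose first that the data are defined over $\overline{\mathbb Q}$. Let $s$ be a complex point with $Z_s$ negligible. Spreading out (4.1) shows that $s$ lies in the Zariski closure of the $\overline{\mathbb Q}$-points with negligible fibre. So these points are dense.

Proposition 5.4 and Theorem 4.2 now give $\delta(\nu_Z)=2\rho(\nu_Z)$. These invariants are unaffected by shrinking $S$ or normalizing $Z$. Lemma 3.1(b) gives both assertions.

In general, spread out $(S,\mathcal A,Z)$ to a family $\mathcal S\to T$ of smooth varieties over $\overline{\mathbb Q}$, so that $S$ is the fibre over a generic complex point of $T$. The same specialization argument shows that negligible fibres are dense in $\mathcal S$. Apply the first case to $\mathcal S$ and restrict to $S$. ∎

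**Proof of Theorem A.** Let $\mathcal M$ be the moduli scheme of pairs $(X,\xi)$ with a level-$3$ structure. It is smooth, and finite and surjective over $M_g$. Let $Z$ be the universal cycle $\mathrm{Ce}_\xi$, and put $\nu=\nu_Z$. We use the following standard facts; see [Ce], [H1] and [Zh, §5].

* There is a decomposition $V_{\mathbb Q}=(\bigwedge^3H_1)(-1)=V_0\oplus H_1$. The summand $V_0$ is an irreducible representation of $\mathrm{Sp}_{2g}$, with $h^{1,-2}=\binom g3>0$.
* The $H_1$-component of the Abel–Jacobi class of $\mathrm{Ce}_e$, or of $\Delta_e$, is a nonzero rational multiple of $e-\xi$. In particular a multiple of $\nu$ lies in $J(V_0)$.
* The normal function $\nu$ is not torsion on any component of $\mathcal M$.

If $\mathrm{Jac}\,X$ has Mumford–Tate group $\mathrm{GSp}_{2g}$, then $V_0$ is an irreducible Hodge structure of level $3$. Hence:

$(*)$ For such $X$, every Hodge substructure of $V$ of type $\{(-1,0),(0,-1)\}$ meets $V_0$ trivially.

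Let $S_1,\dots,S_m$ be the irreducible components of the Zariski closure of the set of points of $\mathcal M$ with negligible Ceresa cycle. Suppose that $S_i$ does not map into a proper special subvariety of $A_g$. Then it has a point with Mumford–Tate group $\mathrm{GSp}_{2g}$. Apply Theorem B to a resolution of $S_i$. By $(*)$, the resulting subvariation $W$ meets $V_0$ trivially. So $\nu$ is torsion on $S_i$.

In particular, no $S_i$ is a component of $\mathcal M$. Let $M_g^\circ$ be the complement of the images of the $S_i$. It is dense and open. It is defined over $\mathbb Q$, because negligibility is invariant under $\mathrm{Aut}(\mathbb C)$.

For (1), suppose that $\Delta_e$ or $\mathrm{Ce}_e$ is torsion. Then $e-\xi$ is torsion, so with rational coefficients the cycle equals $\Delta_\xi$ or $\mathrm{Ce}_\xi$. By [Zh, Theorem 1.5.5], $\mathrm{Ce}_\xi$ is torsion. Hence $X\notin M_g^\circ$.

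For (2), suppose that a positive multiple of either cycle is algebraically trivial. This condition does not depend on $e$, and the formulas of [Zh, Theorem 1.5.5] show that it then holds for $\mathrm{Ce}_\xi$. So a multiple of $\nu(X)$ lies in an abelian subvariety $J(W)$, with $W$ of type $\{(-1,0),(0,-1)\}$. By $(*)$, $\nu(X)$ is torsion. Thus $\mathrm{Ce}_\xi$ is negligible, and $X\notin M_g^\circ$.

For the last assertion, consider the $S_i$ that map into a proper special subvariety of $A_g$, and choose one such subvariety for each. On every other $S_i$, the normal function $\nu$ is torsion. By [Zh, Theorem 1.5.5], $\Delta_\xi$ is the image of $\mathrm{Ce}_\xi$ under a correspondence with rational coefficients. So $\mathrm{AJ}(\Delta_\xi)$ is torsion at every point of these finitely many varieties. By analyticity and Baire's theorem, it is killed there by a single integer $N_g$. The Abel–Jacobi map is injective on homologically trivial torsion cycles of codimension two ([Bl], [MS, §18]). Hence $N_g\Delta_\xi=0$ at every point of these varieties where $\Delta_\xi$ is torsion. ∎

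## References

[An] Y. André, *Mumford–Tate groups of mixed Hodge structures and the theorem of the fixed part*, Compositio Math. 82 (1992).

[BT] B. Bakker, J. Tsimerman, *Functional transcendence of periods and the geometric André–Grothendieck period conjecture*, arXiv:2208.05182.

[BU] G. Baldi, D. Urbanik, *Effective atypical intersections and applications to orbit closures*, preprint (2024).

[Be] A. Beilinson, *Height pairing between algebraic cycles*, Lecture Notes in Math. 1289 (1987).

[BN] G. Binyamini, D. Novikov, *The Pila–Wilkie theorem for subanalytic families: a complex analytic approach*, Compositio Math. 153 (2017).

[Bl] S. Bloch, *Torsion algebraic cycles and a theorem of Roitman*, Compositio Math. 39 (1979).

[Bo] S. Boucksom, *On the volume of a line bundle*, Internat. J. Math. 13 (2002).

[BP] P. Brosnan, G. Pearlstein, *On the algebraicity of the zero locus of an admissible normal function*, Compositio Math. 149 (2013).

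[Ce] G. Ceresa, *$C$ is not algebraically equivalent to $C^-$ in its Jacobian*, Ann. of Math. 117 (1983).

[Cl] L. Clozel, *Équivalence numérique et équivalence cohomologique pour les variétés abéliennes sur les corps finis*, Ann. of Math. 150 (1999).

[De] P. Deligne, *Hodge cycles on abelian varieties*, Lecture Notes in Math. 900 (1982).

[DM] C. Deninger, J. Murre, *Motivic decomposition of abelian schemes and the Fourier transform*, J. reine angew. Math. 422 (1991).

[GH] Z. Gao, P. Habegger, *The relative Manin–Mumford conjecture*, arXiv:2303.05045.

[GZ] Z. Gao, S.-W. Zhang, *Heights of Ceresa and Gross–Schoen cycles*, arXiv:2407.01304.

[GR] É. Gaudron, G. Rémond, *Polarisations et isogénies*, Duke Math. J. 163 (2014).

[Gu] K. Gu, *The Beilinson–Bloch heights of generalized Ceresa cycles*, arXiv:2609.33223.

[H1] R. Hain, *Torelli groups and geometry of moduli spaces of curves*, MSRI Publ. 28 (1995).

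[H2] R. Hain, *The rank of the normal functions of the Ceresa and Gross–Schoen cycles*, Forum Math. Sigma 13 (2025).

[Ke] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).

[KT] M. Kerr, S. Tayou, *On the torsion locus of the Ceresa normal function*, arXiv:2406.19366.

[K1] K. Künnemann, *Projective regular models for abelian varieties, semistable reduction, and the height pairing*, Duke Math. J. 95 (1998).

[K2] K. Künnemann, *Height pairings for algebraic cycles on abelian varieties*, Ann. Sci. École Norm. Sup. 34 (2001).

[LS] J. Laga, A. Shnidman, *Vanishing criteria for Ceresa cycles*, Compositio Math. (2025).

[MW] D. Masser, G. Wüstholz, *Endomorphism estimates for abelian varieties*, Math. Z. 215 (1994).

[MS] A. Merkurjev, A. Suslin, *$K$-cohomology of Severi–Brauer varieties and the norm residue homomorphism*, Izv. Akad. Nauk SSSR 46 (1982).

[Pi] J. Pila, *O-minimality and the André–Oort conjecture for $\mathbb C^n$*, Ann. of Math. 173 (2011).

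[Se] C. S. Seshadri, *Geometric reductivity over arbitrary base*, Adv. Math. 26 (1977).

[YZ] X. Yuan, S.-W. Zhang, *Adelic line bundles on quasi-projective varieties*, arXiv:2105.13587.

[Zh] S.-W. Zhang, *Gross–Schoen cycles and dualising sheaves*, Invent. Math. 179 (2010); arXiv:0812.0371.
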